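\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}
\usepackage{enumerate}
\usepackage[vlined]{algorithm2e}
\RestyleAlgo{ruled}
\LinesNumbered

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ter}{\mathsf{Ter}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\Lab}{\mathsf{L}}

\title{Near-Optimal Connectivity Labels\\ for Any Number of Vertex Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

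\begin{abstract}
An $f$-vertex fault tolerant ($f$-VFT) connectivity labeling scheme gives each vertex of an $n$-vertex graph $G$ a label, so that the labels of $s$, $t$ and at most $f$ failed vertices $F$ determine whether $s$ and $t$ are connected in $G\setminus F$. [Parter and Petruschka, DISC 2022] achieved $O(\log^3 n)$ bits for $f=2$. For general $f$, the shortest known labels have $\widetilde O(f^2)$ bits, both with randomization [Long, Pettie and Saranurak, SODA 2025] and without it [Long, 2026]. The known lower bound is $\Omega(f+\log n)$.

We give a deterministic scheme with labels of $f\log n\cdot\log^{O(1)}(2f)$ bits, computable in polynomial time for every $f$. This yields the optimal length $\Theta(\log n)$ for two failures, and for any constant number of failures. In general, the length is optimal up to a factor polylogarithmic in $f$ alone, as a counting argument gives a lower bound of $\Omega(f\log(n/f))$ bits for deterministic schemes. The construction is based on a hierarchy that combines low-degree trees with unbreakable sets, which allows us to use sparse recovery of vertex neighborhoods in place of edge sketches.
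\end{abstract}

\tableofcontents

\section{Introduction}

A fault-tolerant connectivity labeling scheme is a data structure that is split among the vertices of a graph. A query $\langle s,t,F\rangle$ asks whether $s$ and $t$ remain connected after the failure of $F$, and the decoder sees nothing but the labels of $s$, $t$ and the members of $F$. The goal is to minimize the length of the longest label. The model is due to Courcelle and Twigg \cite{CT07}. We call a scheme $f$-VFT if it supports every set $F$ of at most $f$ vertices.

Edge failures in general graphs are by now well understood. Dory and Parter \cite{DP21} gave randomized labels of polylogarithmic length. After the works \cite{IEWM23,LPS25}, Long, Pettie and Saranurak \cite{LPS26} obtained deterministic labels of $O(\log^2 n)$ bits for any number of failed edges.

Vertex failures are harder, since one of them can shatter a spanning tree into many parts. Parter and Petruschka \cite{PP22} gave $2$-VFT labels of $O(\log^3 n)$ bits. Parter, Petruschka and Pettie \cite{PPP24} reached $\poly(f,\log n)$ bits for all $f$, and observed a lower bound of $\Omega(f+\log n)$. The upper bound was then lowered to $\widetilde O(f^2)$, first with randomization \cite{LPS25} and recently without it, by Long \cite{Lon26}; see Table \ref{tab:results}. Two gaps were left: a factor of $f$ when there are many failures, and a polylogarithmic factor in $n$ when there are few. This paper addresses both.
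\begin{quote}
\emph{Can $f$-VFT labels be nearly linear in $f$, and at the same time only logarithmic in $n$?}
\end{quote}

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\hline
Reference & Failures & Label length & Type\\
\hline
\cite{PP22} & $2$ & $O(\log^3 n)$ & deterministic\\
\cite{PPP24} & $f$ & $O(f^3\log^5 n)$ & Monte Carlo\\
\cite{PPP24} & $f$ & $O(f^7\log^{13} n)$ & deterministic\\
\cite{LPS25} & $f$ & $O(f^2\log^6 n)$ & Monte Carlo\\
\cite{LPS25} & $f$ & $O(f^4\log^{7.5} n)$ & deterministic\\
\cite{Lon26} & $f$ & $\widetilde O(f^2)$ & deterministic\\
Theorem \ref{thm:main} & $f$ & $f\log n\cdot\log^{O(1)}(2f)$ & deterministic\\
\hline
\end{tabular}
\caption{VFT connectivity labels for general graphs. The notation $\widetilde O$ hides $\poly(\log n)$ factors.}
\label{tab:results}
\end{table}

\paragraph{Low-Degree Hierarchies.}
The known schemes for general $f$ descend from the connectivity oracle of Duan and Pettie \cite{DP20}. It decomposes the graph into a hierarchy of low-degree trees, and replaces the parts that a query does not affect by shortcuts between their neighbors. We follow the same outline. We also use the principle that sufficiently large pieces of a well-connected set are automatically connected to each other. It goes back to P\u{a}tra\c{s}cu and Thorup \cite{PT07}, and was applied to vertex failures in \cite{LS22,LPS25,Lon26}.

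\paragraph{Unbreakable Decompositions.}
A vertex set is \emph{unbreakable} if no small separator has many of its vertices on both sides. Tree decompositions with unbreakable bags were introduced by Cygan et al.\ \cite{CLP19}, and underlie the centralized vertex-failure oracles of \cite{PSS22,LLP26}. The algorithms that compute them with parameters linear in $f$ take time exponential in $f$ \cite{CKL21,ALL24,Kor25}. For edge cuts, Lokshtanov, Saurabh and Surianarayanan \cite{LSS20} gave a polynomial-time algorithm with a polynomial loss in the parameters. We need a near-linear dependence on $f$ in polynomial time, so we develop a variant suited to our purpose.

\paragraph{Additional Related Work.}
Labels that decide whether $G\setminus F$ is connected as a whole are much longer than labels for a given pair. They need about $n^{1-1/f}$ bits \cite{LPS25}, which is nearly attained in \cite{JPP25}. For approximate distance labels under vertex failures, see \cite{Lon26}.

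\subsection{Our Contribution}

Our main result answers the question above affirmatively.

\begin{theorem}[$f$-VFT Connectivity Labels]\label{thm:main}
For every $n$-vertex graph and every $1\le f\le n$, there is a deterministic $f$-VFT connectivity labeling scheme with label length $f\log n\cdot\log^{O(1)}(2f)$ bits. The labels are computed in $\poly(n)$ time, and the decoding algorithm takes $\poly(f,\log n)$ time.
\end{theorem}

All exponents in the theorem are absolute constants. In particular, the dual failure bound of \cite{PP22} drops from $O(\log^3 n)$ to the optimum.

\begin{corollary}[Constant Number of Failures]
For every constant $f\ge1$, the optimal length of $f$-VFT connectivity labels is $\Theta(\log n)$ bits.
\end{corollary}

\paragraph{Lower Bound.}
A small variation on the counting arguments of \cite{DP20,PPP24} shows that the factors $f$ and $\log n$ must indeed be multiplied.

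\begin{theorem}\label{thm:lower}
Let $1\le f\le n/4$. Every $f$-VFT scheme that answers all queries correctly on all $n$-vertex graphs has label length at least $\frac f3\log\frac{n}{2f}-1$.
\end{theorem}

Since $\log n\le\log(n/f)\cdot\log(2f)$ in this range, Theorem \ref{thm:main} is optimal up to a factor of $\log^{O(1)}(2f)$. We do not know whether this factor can be removed, and we have not optimized its exponent. Nor have we optimized the polynomial preprocessing time; for $f=2$ we do not claim the $\widetilde O(n^2)$ time of \cite{PP22}.

\subsection{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. We assume that $G=(V,E)$ is connected; otherwise we label each component separately and add its $O(\log n)$-bit ID. A \emph{fault set} is a set of at most $f$ vertices, and in a query $\langle s,t,F\rangle$ we assume $s,t\notin F$. Components are regarded as vertex sets, and a vertex set is \emph{connected} if it induces a connected subgraph. The \emph{boundary} $N(Z)$ of a set $Z$ consists of the vertices outside $Z$ that have a neighbor in $Z$. All algorithms are deterministic.

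\begin{lemma}[Tree Splitting, folklore]\label{lem:split}
A tree with maximum degree at most $\Delta\geq1$ and at least $m\ge1$ marked vertices can be partitioned, in polynomial time, into vertex-disjoint subtrees having between $m$ and $(\Delta+1)m$ marked vertices each.
\end{lemma}
\begin{proof}
Root the tree. While at least $m$ marked vertices remain, detach a minimal rooted subtree with at least $m$ of them. It has at most $1+\Delta(m-1)\le\Delta m$ marked vertices. Add what is left at the end to the last detached subtree.
\end{proof}

\paragraph{Sparse Recovery.}
We use a linear sketch that recovers the support of a sparse vector and never errs on a dense one. This is possible because our vectors are nonnegative. The proof combines standard tools and appears in Appendix \ref{sec:sketch}.

\begin{lemma}\label{lem:sketch}
Let $2\le\tau\le m$, and let $Y\subseteq\{1,\dots,\nu\}$ with $|Y|\le m$. In $\poly(\nu,m)$ time one can compute a \emph{key} of $O(\log(\nu m))$ bits. It specifies a prime $p=O(\nu+m^2)$ and a linear map $\sk:\mathbb Z^Y\to\mathbb F_p^{w}$ with $w=\tau\log^{O(1)}m$. Given $\tau$, $m$ and the key, but not $Y$, one can do the following in $\poly(m,\log\nu)$ time.
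\begin{enumerate}[(1)]
\item Given $y\in Y$, compute the sketch of the unit vector at $y$.
\item Given $\sk(z)$ for some $z\in\{0,\dots,m\}^Y$, decide whether $|\supp z|\le\tau$, and if so output $\supp z$.
\end{enumerate}
\end{lemma}

\section{Connectivity Labels from Anchored Hierarchies}\label{sec:labels}

\subsection{Technical Overview}

Suppose first that $G$ has a spanning tree of low degree, and that for every fault set $F$, all components of $G\setminus F$ except one \emph{giant} have at most $b$ vertices. The failures cut the tree into few pieces. Sum the adjacency vectors of the vertices in a piece. If the support of the sum exceeds $b+f$, the piece lies in the giant. Otherwise the sum is sparse, and a sketch of about $b+f$ words reveals all the neighbors of the piece. The point is that we count neighbors rather than edges. A piece may send $\Theta(f^2)$ edges to $F$, but these occupy only $f$ coordinates, and there is no need to cancel them.

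For a general graph we build a hierarchy of regions in which each core behaves like the graph above. A region that the query does not meet acts as a hyperedge on its boundary, and we include such hyperedges in the adjacency vectors. All boundaries have size at most $b$, which serves two purposes. A failed vertex can list the boundaries of the regions containing it, so the decoder can subtract the affected hyperedges. Also, the adjacency between a piece and the boundary of its region can be stored exactly.

It remains to avoid paying $\log n$ bits per word at every level. We divide each core into groups that are small enough for a vertex to refer to only $\poly(b)$ vertices per level. Vertices referred to from a large child region get short names. As in heavy-path routing labels \cite{TZ01}, the name lengths then telescope along the hierarchy.

\paragraph{Anchored Hierarchies.}
A \emph{hierarchy} is a rooted tree of vertex sets, called \emph{regions}, whose root is $V$. Each region $R$ has a nonempty \emph{core} $X_R\subseteq R$, and its children are the components of $G[R\setminus X_R]$. The cores partition $V$, and the \emph{home} of a vertex is the region whose core contains it. For a child $R'$ of $R$ we have $N(R')\subseteq X_R\cup N(R)$. Hence the home of any vertex in $N(R')$ is a proper ancestor of $R'$.

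\begin{definition}\label{def:anchored}
Let $b\ge\max\{f,h,2\}$. A hierarchy is \emph{$(b,h)$-anchored} if every core $X_R$ is partitioned into \emph{groups}, every group $g$ has a tree $T_g$ in $G$ and a connected \emph{territory} $\Ter(g)$ with $g\subseteq V(T_g)\subseteq\Ter(g)\subseteq R$, and the following hold for every region $R$.
\begin{enumerate}[(H1)]
\item $|N(R)|\le b$, and every group has at most $b$ vertices.
\item Every $T_g$ has maximum degree at most $h$, and every vertex lies in the territories of at most $h$ groups of $R$.
\item For every fault set $F$ there is a set $\Gamma_R$, which is either empty or a component of $G\setminus F$, with two properties. Every other component contains at most $b$ vertices of $X_R$. Every group of $R$ whose territory avoids $F$ is contained in $\Gamma_R$.
\end{enumerate}
\end{definition}

Theorem \ref{thm:main} is immediate from the next two statements. We prove the first in the rest of this section, and the second in Sections \ref{sec:hierarchy} and \ref{sec:splitters}.

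\begin{theorem}\label{thm:labels}
Given a $(b,h)$-anchored hierarchy of depth $d$, one can compute in $\poly(n,b)$ time $f$-VFT labels of $bh^2(d+\log n)\log^{O(1)}b$ bits, with decoding time $\poly(b,d,\log n)$.
\end{theorem}

\begin{theorem}\label{thm:hierarchy}
One can compute in $\poly(n)$ time a $(b,h)$-anchored hierarchy of depth $O(h\log n)$, with $b=O(f\log^5(2f))$ and $h=O(\log(2f))$.
\end{theorem}

\subsection{Links and Neighborhood Vectors}

Let $u\in X_R$. A \emph{link at $u$} is one of the following:
\begin{itemize}
\item an edge $uv$ with $v\in X_R\cup N(R)$, whose \emph{ends} are $u$ and $v$;
\item a region $Z$ with $u\in N(Z)$, whose \emph{ends} are the vertices of $N(Z)\cap(X_R\cup N(R))$.
\end{itemize}
In the second case $Z$ is a proper descendant of $R$. A \emph{partner} of $u$ is a vertex $v\ne u$ that is an end of a link at $u$.

For a query $\langle s,t,F\rangle$, let $Q=F\cup\{s,t\}$. A region is \emph{affected} if it meets $Q$. A link is \emph{intact} if it is an edge or an unaffected region. A \emph{$Q$-partner} of $u$ is a vertex $v\neq u$ that is an end of an intact link at $u$. If neither $u$ nor its $Q$-partner $v$ has failed, then they are connected in $G\setminus F$.

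We will select a set $\Sel(u)$ of links at $u$, independently of the query. Let $z(u)$ be the sum, over the links in $\Sel(u)$, of the indicator vectors of their sets of ends. This vector is indexed by $X_R\cup N(R)$. Let $z_Q(u)$ be the same sum over the intact links in $\Sel(u)$ only. For $P\subseteq X_R$, put $z(P)=\sum_{u\in P}z(u)$ and $z_Q(P)=\sum_{u\in P}z_Q(u)$. Set $\tau=b+f$.

\begin{lemma}\label{lem:select}
One can choose $\Sel(u)$ of size at most $\sigma=O(b^3)$ so that for every query:
\begin{enumerate}[(1)]
\item every $Q$-partner of $u$ in $N(R)$ is in $\supp z_Q(u)$;
\item either every $Q$-partner of $u$ in $X_R$ is in $\supp z_Q(u)$, or $|X_R\cap\supp z_Q(u)|>\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose all partners of $u$ in $N(R)$. Also choose $(f+2)b+\tau+1$ partners in $X_R$, or all of them if there are fewer. For each chosen $v$, select the edge $uv$ if it exists. Otherwise, consider the inclusion-minimal regions $Z$ with $u,v\in N(Z)$, and select $f+3$ of them, or all if there are fewer. This selects $O(b^3)$ links.

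Every chosen $Q$-partner $v$ is in $\supp z_Q(u)$. This is clear if $uv$ is an edge. If $f+3$ minimal regions were selected for $v$, then they are disjoint, so one avoids $Q$. If all were selected, then an unaffected region with $u,v$ on its boundary contains a selected one. This proves (1), and also (2) when all partners in $X_R$ were chosen.

Finally, a partner in $X_R$ that is not a $Q$-partner lies on the boundary of an affected child of $R$. There are at most $(f+2)b$ such vertices. So if not all partners in $X_R$ were chosen, more than $\tau$ of the chosen ones are $Q$-partners.
\end{proof}

Fix such a bound $\sigma\geq 2$ and put $m=b^2\sigma$. By (H1), the entries of $z(g)$ sum to at most $m$ for every group $g$. We write $Y_g=X_R\cap\supp z(g)$, so $|Y_g|\le m$.

\subsection{Construction of the Labels}

\paragraph{Names.}
Fix a region $R$. Its \emph{parts} are its children and the singletons $\{x\}$ with $x\in X_R$; they partition $R$. Number the children by nonincreasing size, so that a child $o$ has number at most $|R|/|o|$. A group of $R$ is \emph{relevant} to a part $o$ if
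\begin{itemize}
\item $o$ is a child and the group meets $N(o)$, or
\item the group meets $g\cup Y_g$ for some group $g$ of $R$ whose territory meets $o$.
\end{itemize}
The \emph{weight} of a group is the total size of the parts to which it is relevant. Number the groups of $R$ by nonincreasing weight. The $j$-th vertex of the $i$-th group gets the \emph{name} $b(i-1)+j$, from which $i$ and $j$ can be read.

\begin{claim}\label{claim:names}
In a group relevant to $o$, all names are at most $\poly(b)\cdot|R|/|o|$.
\end{claim}
\begin{proof}
A territory is connected and meets $X_R$, so if it meets a child $o$ then it meets $N(o)$. By (H1) and (H2), at most $bh$ territories of groups of $R$ meet any one part. Hence at most $\kappa=b+bh(m+1)$ groups are relevant to any one part, and the total weight is at most $\kappa|R|$. A group relevant to $o$ has weight at least $|o|$, so its number is at most $\kappa|R|/|o|$.
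\end{proof}

\paragraph{Summaries.}
For each group $g$ of $R$, apply Lemma \ref{lem:sketch} to the set of names of $Y_g$, with $\nu$ the largest of them (or $1$ if there are none). Call the resulting map $\sk_g$. The \emph{summary} of a set $P\subseteq g$ consists of
\[
\text{the $|g|$-bit indicator of $P$,}\qquad z(P)|_{N(R)},\qquad \sk_g\big(z(P)|_{Y_g}\big).
\]
Summaries are additive over disjoint unions. For $x\in V(T_g)$, the \emph{branches of $g$ at $x$} are the intersections of $g$ with the components of $T_g\setminus\{x\}$. There are at most $h$ of them.

Fix an order on the boundary of each region, and set $m'=(f+2)(h+1)m+1$. The labels are constructed by Algorithm \ref{alg:label}. Integers are written in a self-delimiting code.

\begin{algorithm}[ht]
\caption{Construction of label $\Lab(x)$ for vertex $x$}\label{alg:label}
\textbf{store} the parameters $f,b,h$\;
\For{each region $R\ni x$, from the root downwards}{
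  let $o$ be the part of $R$ containing $x$\;
  \eIf{$x\in X_R$}{
    \textbf{store} the name of $x$\;
  }{
    \textbf{store} the number of the child $o$\;
    \For{each $u\in N(o)$, in order}{
      \textbf{store} the name of $u$ if $u\in X_R$, and its position in $N(R)$ otherwise\;
      \textbf{store} whether $o\in\Sel(u)$\;
    }
  }
  \textbf{store} $\min\{z(X_R)_v,\,m'\}$ for each $v\in N(R)$\;
  \For{each group $g$ of $R$ with $x\in\Ter(g)$}{
    \textbf{store} the number of $g$, the key of $\sk_g$, and the summary of $g$\;
    \textbf{store} whether $x\in V(T_g)$, and if so the summaries of the branches of $g$ at $x$\;
  }
}
\end{algorithm}

\paragraph{Label Size.}
By Claim \ref{claim:names}, every number, name, key and sketch entry stored for $R$ fits in a word of $O(\log b+\log(|R|/|o|))$ bits. The record for $R$ has $O(b)$ words in addition to at most $h(h+1)$ summaries, each of $b\log^{O(1)}b$ words. The part $o$ is the next region containing $x$, or is $\{x\}$ in the last record. Therefore the terms $\log(|R|/|o|)$ sum to exactly $\log n$. The total is $bh^2(d+\log n)\log^{O(1)}b$ bits. The construction clearly takes $\poly(n,b)$ time.

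\subsection{Decoding Algorithm}

We identify a region by the sequence of child numbers leading to it, and a vertex by its home and its name. Reading the labels of $Q$ from the root downwards, the decoder obtains the identities of the vertices of $Q$, of all affected regions, and of the vertices on their boundaries. For every affected $Z$ and $u\in N(Z)$, it also knows whether $Z\in\Sel(u)$. It performs Steps (1)--(3) for every affected region $R$.

\bigskip\noindent\textbf{Step (1): Finding the pieces.}
A group $g$ of $R$ is \emph{touched} if $\Ter(g)$ meets $Q$. The labels list exactly the touched groups, and there are at most $(f+2)h$ of them. The \emph{pieces} of a touched group $g$ are its nonempty intersections with the components of $T_g\setminus F$.

Let $u\in g\setminus F$. For $x\in F\cap V(T_g)$, let $A_x$ be the complement in $g$ of the branch at $x$ that contains $u$. The piece containing $u$ is $g\setminus\bigcup_xA_x$. If $T_g$ is rooted at $u$, then $A_x$ is the intersection of $g$ with the subtree of $x$, so any two of these sets are nested or disjoint. We obtain the summary of the piece by subtracting the summaries of the distinct maximal sets $A_x$ from that of $g$.

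\bigskip\noindent\textbf{Step (2): Removing the affected links.}
For $P\subseteq X_R$, let $c_Z(P)=|\{u\in P: Z\in\Sel(u)\}|$. Then
\begin{equation}\label{eq:subtract}
z_Q(P)=z(P)-\sum_{Z}c_Z(P)\cdot\mathbf 1_{N(Z)\cap(X_R\cup N(R))},
\end{equation}
where $Z$ ranges over the affected proper descendants of $R$. For a piece $P$ of $g$, the decoder knows all the subtracted vectors. Whenever $c_Z(P)>0$ we have $N(Z)\cap X_R\subseteq Y_g$, so it can also compute their sketches. It thus obtains $z_Q(P)|_{N(R)}$ and the sketch of $z_Q(P)|_{Y_g}$.

Call $P$ \emph{sparse} if $|X_R\cap\supp z_Q(P)|\le\tau$, and \emph{dense} otherwise. By Lemma \ref{lem:sketch}, the decoder can tell which holds, and for sparse $P$ it recovers all of $\supp z_Q(P)$.

\bigskip\noindent\textbf{Step (3): The untouched groups.}
Let $P_R$ be the union of the untouched groups of $R$. By (H3), $P_R\subseteq\Gamma_R$. For $v\in N(R)$, Eq.~\eqref{eq:subtract} gives $z_Q(P_R)_v=z(X_R)_v-\delta_v$, where
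\[
\delta_v=\sum_{g\text{ touched}}z(g)_v+\sum_{Z:\,v\in N(Z)}c_Z(P_R)
\]
and $Z$ ranges as before. The decoder can compute $\delta_v$, since the name of a vertex reveals its group. The first sum is at most $(f+2)hm$. Every vertex counted in the second sum is on the boundary of an affected child of $R$, so that sum is at most $(f+2)b\sigma$. Thus $\delta_v<m'$, and $z_Q(P_R)_v>0$ if and only if $\min\{z(X_R)_v,m'\}>\delta_v$. The decoder therefore knows $N(R)\cap\supp z_Q(P_R)$.

\bigskip\noindent\textbf{Step (4): The query graph.}
Build a graph $\mathcal H$ with a node for every piece, and a node $\gamma_R$ for every affected region $R$. For a vertex $v\notin F$ whose home $R$ is affected, let $[v]$ be the piece containing $v$ if its group is touched, and $\gamma_R$ otherwise. This node can be computed from the identity of $v$. For every affected $R$ add the following edges, where $P$ ranges over the pieces in $X_R$ and $v$ over vertices outside $F$.
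\begin{enumerate}[(E1)]
\item Join $P$ to $[v]$ for $v\in N(R)\cap\supp z_Q(P)$, and join $\gamma_R$ to $[v]$ for $v\in N(R)\cap\supp z_Q(P_R)$.
\item If $P$ is sparse, join it to $[v]$ for $v\in X_R\cap\supp z_Q(P)$.
\item If $P$ is dense, join it to $\gamma_R$.
\end{enumerate}
Answer affirmatively if and only if $[s]$ and $[t]$ are connected in $\mathcal H$. All steps take $\poly(b,d,\log n)$ time, so the next lemma completes the proof of Theorem \ref{thm:labels}.

\begin{lemma}
The nodes $[s],[t]$ are connected in $\mathcal H$ if and only if $s,t$ are connected in $G\setminus F$.
\end{lemma}
\begin{proof}
Associate each piece with the component of $G\setminus F$ containing it, and $\gamma_R$ with $\Gamma_R$. Then $[v]$ is associated with the component of $v$. An edge of type (E1) or (E2) comes from an intact link, so its endpoints are associated with the same component. The component of a dense piece contains more than $\tau-f=b$ vertices of $X_R$, so it is $\Gamma_R$ by (H3). Hence the same holds for edges of type (E3). This proves the ``only if'' direction.

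Conversely, take an $s$-$t$ path in $G\setminus F$. Call a vertex \emph{active} if its home is affected; $s$ and $t$ are active. Let $u,v$ be consecutive active vertices on the path. It suffices to connect $[u]$ to $[v]$. Every inactive vertex lies in a maximal unaffected region, and the boundary of such a region is active. Therefore either $uv$ is an edge, or $u,v\in N(Z)$ for an unaffected region $Z$. In both cases the homes of $u$ and $v$ are nested. Say the home $R$ of $u$ is the smaller one. Then $v\in X_R\cup N(R)$, and $v$ is a $Q$-partner of $u$.

If $v\in N(R)$, then (E1) joins $[u]$ to $[v]$ by Lemma \ref{lem:select}(1). If $v\in X_R$, then $u$ is also a $Q$-partner of $v$. If one of $[u],[v]$ is a sparse piece, then (E2) joins them by Lemma \ref{lem:select}(2). Otherwise each of them is $\gamma_R$ or a dense piece, and they are connected through $\gamma_R$.
\end{proof}

\section{Constructing Anchored Hierarchies}\label{sec:hierarchy}

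In this section we prove Theorem \ref{thm:hierarchy}. We use the following objects, which play the role of a central bag in an unbreakable tree decomposition.

\begin{definition}
Let $\emptyset\ne S\subseteq V$. A set $U^+\subseteq V$ is a \emph{$k$-splitter for $S$} if:
\begin{enumerate}[(S1)]
\item every component $D$ of $G\setminus U^+$ has $|D\cap S|\le|S|/2$ and $|N(D)|\le k$;
\item for every fault set $F$, at most one component of $G\setminus F$ has more than $k$ vertices of $U^+$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:splitter}
There is an integer $k=O(f\log^3(2f))$, $k\ge f$, such that a $k$-splitter for any given $S$ can be computed in $\poly(n)$ time.
\end{theorem}

The proof is deferred to Section \ref{sec:splitters}. Set
\[
L=\lfloor\log k\rfloor+1,\qquad h=L+2,\qquad \beta=hk,\qquad b=(h+1)(2\beta+1).
\]
Note that $2^L>k$ and $b\ge7\beta$.

The hierarchy is built from the top in \emph{phases}. A phase receives a connected set $R$ with $|N(R)|\le4\beta$; initially $R=V$. It computes a $k$-splitter $U^+$ in $G$ for
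\[
S=\begin{cases}R&\text{if }|N(R)|\le3\beta,\\ N(R)&\text{otherwise.}\end{cases}
\]
The vertices of $U=U^+\cap R$ are the \emph{terminals} of the phase. There is at least one. Otherwise $R$ lies in one component $D$ of $G\setminus U^+$. For $S=R$ this contradicts (S1), and for $S=N(R)$ it gives $|N(R)|\le|N(R)|/2+k$, contradicting $|N(R)|>3\beta$.

\subsection{Covering the Terminals by Low-Degree Trees}

For $Z\subseteq R$, a set $K\subseteq Z$ is \emph{linked in $Z$} if $G[Z]$ contains vertex-disjoint paths, one from each vertex of $K$ to a terminal. Paths of length zero are allowed.

\begin{lemma}[Trimming]\label{lem:trim}
Let $\mathcal T$ be a family of disjoint trees in $G[Z]$. In polynomial time one can find a set $K$ linked in $Z$, and extend the trees to disjoint trees in $G[Z]$ that cover $K$, such that:
\begin{enumerate}[(1)]
\item $K$ contains all terminals of the original trees;
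\item every component of $G[Z\setminus K]$ that contains a terminal avoids the original trees;
\item degrees in the trees grow by at most $1$, and new vertices have degree at most $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be the set of vertices of $\mathcal T$. Let $K$ be a minimum set meeting all paths from $A$ to terminals in $G[Z]$. This gives (1) and (2). By Menger's theorem there are $|K|$ disjoint such paths, each containing one vertex of $K$ and meeting $A$ only in its first vertex. Their final segments show that $K$ is linked. Attach their initial segments, up to $K$, to the trees.
\end{proof}

An \emph{$i$-tree} is a tree in $G[R]$ with at least $2^i$ terminals and maximum degree at most $i+1$. We define a \emph{layering} of a connected set $Z\subseteq R$ recursively. If $Z$ has no terminal, its layering is empty and has depth $0$. Otherwise, a layering of depth at most $i\geq 1$ consists of:
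\begin{itemize}
\item a nonempty set $K_Z$ linked in $Z$;
\item a tree $T_Z$ in $G[Z]$ that contains $K_Z$ and has maximum degree at most $h$;
\item layerings of depth at most $i-1$ of all components of $G[Z\setminus K_Z]$.
\end{itemize}
The sets $Z$ with terminals that appear in this recursion are called \emph{zones}.

\begin{lemma}\label{lem:layer}
Given a connected $Z\subseteq R$ and $0\le i\le L$, one can find in polynomial time either an $i$-tree in $G[Z]$ or a layering of $Z$ of depth at most $i$.
\end{lemma}
\begin{proof}
For $i=0$, return a terminal of $Z$ if there is one, and the empty layering otherwise. For $i>0$, call the procedure on $(Z,i-1)$. If it returns a layering, we are done. Otherwise it returns an $(i-1)$-tree $T$. Trim $\{T\}$ to get $K_Z$ and the extended tree $T_Z$. Call the procedure on $(D,i-1)$ for every component $D$ of $G[Z\setminus K_Z]$.

If all these calls return layerings, we have a layering of depth at most $i$. Otherwise one of them returns an $(i-1)$-tree $T'$, which is disjoint from $T$ by Lemma \ref{lem:trim}(2). Joining $T$ to $T'$ by a shortest path in $G[Z]$ gives an $i$-tree. Each vertex takes part in at most $2^{i+1}\le4k$ calls, so the time is polynomial.
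\end{proof}

Start with $\mathcal T=\emptyset$ and $K_0=\emptyset$. Apply Lemma \ref{lem:layer} with $i=L$ to every component of $G[R\setminus K_0]$. If some call returns an $L$-tree, add one such tree to $\mathcal T$; it is disjoint from the earlier ones by Lemma \ref{lem:trim}(2). Then trim the unextended family $\mathcal T$ in $R$ to get a new $K_0$, and repeat.

This stops after at most $n$ iterations. At the end, $K_0$ is linked in $R$ and is covered by disjoint \emph{top trees}, the extensions of the members of $\mathcal T$. Each top tree has more than $k$ terminals and maximum degree at most $h$. Every component of $G[R\setminus K_0]$ has a layering of depth at most $L$. Let
\[
X^*=K_0\cup\bigcup_{\text{zones }Z}K_Z.
\]
This set contains all terminals. Zones at the same depth are disjoint, so $X^*$ is the union of at most $L+1$ \emph{layers}, each linked in $R$.

For a fault set $F$, let $\Gamma$ be the component of $G\setminus F$ with more than $k$ terminals, or $\emptyset$ if there is none. It is unique by (S2).

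\begin{claim}\label{claim:thin}
Every component of $G\setminus F$ other than $\Gamma$ contains at most $2\beta$ vertices of $X^*$.
\end{claim}
\begin{proof}
Consider the paths linking one layer to the terminals. A path that starts in the component either meets $F$ or ends at one of its at most $k$ terminals. Summing over layers gives at most $(L+1)(f+k)\le2\beta$ vertices.
\end{proof}

\begin{claim}\label{claim:leftover}
Let $R'$ be a component of $G[R\setminus X^*]$. If $S=R$, then $|R'|\le|R|/2$ and $|N(R')|\le4\beta$. If $S=N(R)$, then $|N(R')|\le3\beta$.
\end{claim}
\begin{proof}
The set $R'$ lies in a component $D$ of $G\setminus U^+$. Its boundary is contained both in $D\cup N(D)$ and in $X^*\cup N(R)$. A path from $D\cup N(D)$ to a terminal meets $N(D)$, so each layer has at most $k$ vertices in $D\cup N(D)$. Hence
\[
|N(R')|\le(L+1)k+k+|N(R)\cap D|=\beta+|N(R)\cap D|.
\]
If $S=R$, then $|N(R)|\le3\beta$ and $|R'|\le|D\cap R|\le|R|/2$. If $S=N(R)$, then $|N(R)\cap D|\le2\beta$.
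\end{proof}

\subsection{The Regions of a Phase}

Call a zone $Z$ \emph{large} if $Z\cup N(Z)$ contains more than $3\beta$ vertices of $X^*$, and \emph{small} otherwise. A zone inside a small zone is small.

\paragraph{Small Zones.}
Each small zone $Z$ becomes a region with core $K_Z$. The core is a single group, with tree $T_Z$ and territory $Z$. We have $|K_Z|\le3\beta$. Since $N(Z)\subseteq X^*\cup N(R)$, we also have $|N(Z)|\le7\beta$. So (H1) and (H2) hold. For (H3), take $\Gamma_Z$ to be the component containing $Z$ if $Z$ avoids $F$, and $\emptyset$ otherwise.

\paragraph{The Top Region.}
If $K_0=\emptyset$ and $R$ is itself a small zone, then $R$ was just handled. Otherwise $R$ becomes a region with the nonempty core
\[
X_R=K_0\cup\bigcup_{\text{large zones }Z}K_Z.
\]
Its children are the maximal small zones and some components of $G[R\setminus X^*]$. We take $\Gamma_R=\Gamma$, so the first property in (H3) follows from Claim \ref{claim:thin}. There are two kinds of preliminary groups.
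\begin{itemize}
\item For a top tree $T$, the group $K_0\cap V(T)$ has tree $T$ and territory $V(T)$. If the territory avoids $F$, it lies in $\Gamma$, as it has more than $k$ terminals.
\item For a large zone $Z$, the group $K_Z$ has tree $T_Z$ and territory $Z$. If $Z$ avoids $F$, its component contains $N(Z)\setminus F$, and so has more than $3\beta-f\ge2\beta$ vertices of $X^*$. This component is $\Gamma$ by Claim \ref{claim:thin}.
\end{itemize}
If a preliminary group has more than $2\beta$ vertices, mark them and split its tree by Lemma \ref{lem:split}. Each subtree has between $2\beta+1$ and $b$ marked vertices. These form a new group, with the subtree serving as both tree and territory. If this territory avoids $F$, it lies in $\Gamma$ by Claim \ref{claim:thin}.

Every vertex is in at most one top tree and at most $L$ zones, and splitting does not increase the overlap of territories. Thus (H1)--(H3) hold for $R$.

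\paragraph{Finalizing.}
Every component of $G[R\setminus X^*]$ starts a new phase, which Claim \ref{claim:leftover} permits. By the same claim, the size of the input halves at least once in every two consecutive phases. A phase adds at most $L+1$ levels, so the depth is $O(h\log n)$. There are at most $n$ phases, each taking polynomial time. This proves Theorem \ref{thm:hierarchy}.

\section{Splitters in Polynomial Time}\label{sec:splitters}

We now prove Theorem \ref{thm:splitter}. We first obtain a splitter with small boundaries but with a bound of $O(f^4)$ in (S2). We then thin it out, losing only powers of the logarithm of this bound.

\subsection{A Coarse Splitter}

The exchange step below is the one used for lean tree decompositions \cite{BD02,CKL21}. Lemma \ref{lem:coarse} is a vertex analog of the polynomial-time result of \cite{LSS20}, for a single bag. Put $\Delta=(f+1)^2$ and $t_0=f(f+1)(\Delta+1)$.

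\begin{lemma}\label{lem:coarse}
Given $\emptyset\ne S\subseteq V$, one can compute in polynomial time a set $U$ such that:
\begin{enumerate}[(1)]
\item every component $D$ of $G\setminus U$ has $|D\cap S|\le|S|/2$ and $|N(D)|\le f$;
\item for every fault set $F$, at most one component of $G\setminus F$ has more than $t_0$ vertices of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $U=V$. We maintain (1) and decrease $|U|$ until (2) is certified.

\smallskip\noindent\textbf{Test sets.}
A vertex $v$ is a \emph{hub} if there are $\Delta$ paths from $v$ to $U\setminus\{v\}$ that pairwise share only $v$. For each hub, divide the endpoints of these paths into $f+1$ \emph{test sets} of size $f+1$. Next, delete the hubs, and consider each remaining component $J$ with $|J\cap U|>f$. Take a tree in $G[J]$ that contains $J\cap U$ and has all its leaves in $U$. Its degrees are below $\Delta$, as it has no hub. Split it into subtrees with between $f+1$ and $(\Delta+1)(f+1)$ vertices of $U$. From each subtree take $f+1$ vertices of $U$ as a test set.

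Every component $Z$ of $G\setminus F$ with more than $t_0$ vertices of $U$ contains a test set. Indeed, if $Z$ contains a hub, then the paths to one of its $f+1$ test sets avoid $F$. Otherwise $Z$ lies in some $J$. The subtrees meeting $F$ hold at most $t_0$ vertices of $U$, so $Z$ meets, and hence contains, a subtree avoiding $F$. Consequently, if every two test sets are joined by $f+1$ disjoint paths, then (2) holds.

\smallskip\noindent\textbf{Exchange.}
Otherwise, let $C$ be a minimum set meeting all paths between two test sets $A,B$, with $|C|\le f$. No component of $G\setminus C$ meets both $A$ and $B$. By symmetry, assume that the union $P$ of the components meeting $A$ has at most $|S|/2$ vertices of $S$. Replace $U$ by $U'=(U\setminus P)\cup C$. Since $A\subseteq U\cap(P\cup C)$, we have $|U'|\le|U|-|A|+|C|<|U|$.

Let $D'$ be a component of $G\setminus U'$. If $D'\subseteq P$, then $N(D')\subseteq C$ and (1) holds for $D'$. Otherwise $D'$ avoids $P\cup C$ and lies in a component $D$ of $G\setminus U$. Then $N(D')\subseteq(N(D)\setminus P)\cup(C\cap D)$. By Menger's theorem there are disjoint paths from $A$ to the vertices of $C$ that lie in $P$ except for their last vertices. They start in $U$, so each one that ends in $D$ passes through $N(D)\cap P$. Thus $|C\cap D|\le|N(D)\cap P|$, and $|N(D')|\le|N(D)|\le f$.
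\end{proof}

\subsection{Locally Optimal Separators}

The next lemma uses the spreading-metric relaxation and the rounding of \cite{CKR05}, as applied to small vertex separators in \cite{Lee17,ALLS24}. We run them inside a local search, in order to get a guarantee against every set $F$.

\begin{lemma}\label{lem:lp}
There is an integer $\alpha=O(\log(2f))$ with the following property. Given a connected graph $H$, a set $U$ of terminals and $0<t\le t_0$, one can compute in polynomial time a set $W$ such that:
\begin{enumerate}[(1)]
\item every component of $H\setminus W$ has at most $3t/2$ terminals;
\item for every $F\subseteq V(H)$, all but at most $\alpha|F|$ vertices of $W$ lie in components of $H\setminus F$ with more than $t$ terminals.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|U|\le3t/2$, take $W=\emptyset$. Otherwise put $j=\lfloor3t/2\rfloor+1\le|U|$ and $\eta=\sum_{i=1}^j1/i$. Choose $\alpha\ge6+30\eta$, with one value serving all $t\le t_0$. Start with $W=U$. We maintain (1) and decrease $|W|$ until (2) is certified.

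For vertex lengths $x\ge0$, let $\dist(u,v)$ be the least total length of the vertices on a $u$-$v$ path, counting its endpoints. Maximize $\sum_{u\in W}y_u$ over $x,y\ge0$ subject to
\begin{equation}\label{eq:lp}
\sum_vx_v\le1,\qquad\sum_{p\in U}\max\{0,\,y_u-\dist(u,p)\}\le t\,y_u\quad\text{for all }u\in W.
\end{equation}
With the usual variables for distances and maxima, this is a linear program of polynomial size.

Suppose the optimum is at most $\alpha$. For nonempty $F$, set $x=\mathbf 1_F/|F|$. Set $y_u=1/|F|$ for those $u\in W$ that lie in $F$ or in a component with at most $t$ terminals, and $y_u=0$ for the others. This solution is feasible, so (2) holds. For $F=\emptyset$, (2) holds because $H$ is connected.

Suppose now that a solution has $\sum y_u>\alpha$. Add $1/|V(H)|$ to every $x_v$. The lengths become positive, their sum is at most $2$, and the second constraint in \eqref{eq:lp} still holds. Let $r(v)$ be the $j$-th smallest of the values $\dist(v,p)$, $p\in U$, and let $r^-(v)=r(v)-x_v\ge0$. From $j(y_u-r(u))\le ty_u$ we get $r(u)\ge y_u/3$ for $u\in W$. Concatenating paths gives
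\begin{equation}\label{eq:lip}
r(u)\le r(v)+\dist(u,v)-x_v\qquad\text{for all }u,v.
\end{equation}

\smallskip\noindent\textbf{Rounding.}
We find a set $B$ that satisfies (1) and has $\sum_{v\in B}r^-(v)\le10\eta$. Pick $\delta\in(0,1/4]$ uniformly at random, and a random order of $U$. Write $e(p,v)=\dist(p,v)-x_v$. A terminal $p$ \emph{reaches} $v$ if $e(p,v)\le\delta r(p)$, and \emph{covers} $v$ if $\dist(p,v)\le\delta r(p)$. If some terminal reaches $v$, take the first one. Assign $v$ to it if it covers $v$, and put $v$ in $B$ otherwise.

Each terminal reaches itself, and a terminal that covers a vertex reaches all its neighbors. Hence a component of $H\setminus B$ that contains a terminal is entirely assigned to one $p$. All its vertices are at distance less than $r(p)$ from $p$, so it has at most $j-1\le3t/2$ terminals.

We claim that $\Pr[v\in B]\cdot r^-(v)\le5\eta x_v$. This is clear if $x_v\ge r(v)/2$, so assume otherwise. Call $p$ a \emph{candidate} if $e(p,v)\le r(p)/4$. For a candidate, applying \eqref{eq:lip} in both directions gives
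\[
r(p)\le\tfrac43r(v)\qquad\text{and}\qquad r^-(v)\le\tfrac54r(p).
\]
The first inequality implies $\dist(v,p)\le r(v)/3+x_v<r(v)$, so there are fewer than $j$ candidates. Sort them by $e(p,v)/r(p)$. The $i$-th candidate $p$ puts $v$ in $B$ only if two independent events occur: $\delta$ falls in an interval of length $x_v/r(p)$, and $p$ precedes the $i-1$ earlier candidates in the random order. This has probability at most $4x_v/(i\,r(p))$. Multiplying by $r^-(v)\le5r(p)/4$ and summing over $i$ proves the claim.

So the expectation of $\sum_{v\in B}r^-(v)$ is at most $10\eta$. To derandomize, try the polynomially many essentially different values of $\delta$, and fix the order by conditional expectations. These are easy to compute. If no terminal placed so far reaches $v$, then the first to reach it is uniform among the remaining terminals that reach it.

\smallskip\noindent\textbf{Improving $W$.}
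For $\theta\ge0$ define $I_\theta=\{v:\theta<r^-(v)\}$, $\Lambda_\theta=\{v:r^-(v)\le\theta<r(v)\}$, and
\[
W_\theta=\{u\in W:r(u)\le\theta\}\cup\Lambda_\theta\cup(B\cap I_\theta).
\]
By \eqref{eq:lip}, adjacent vertices $u,v$ satisfy $r^-(u)\le r(v)$, so $N(I_\theta)\subseteq\Lambda_\theta$. A component of $H\setminus W_\theta$ therefore either lies in $I_\theta$ and avoids $B$, or avoids $I_\theta\cup\Lambda_\theta$ and $W$. Thus $W_\theta$ satisfies (1). Moreover,
\[
\int_0^\infty\big(|W_\theta|-|W|\big)\,d\theta=\sum_vx_v+\sum_{v\in B}r^-(v)-\sum_{u\in W}r(u)<2+10\eta-\alpha/3\le0.
\]
So one of the polynomially many sets $W_\theta$ is smaller than $W$, and we continue with it.
\end{proof}

\subsection{Restoring Small Boundaries}

Let $\rho=O(\log(2f))$ be the least integer with $(3/4)^\rho\cdot3t_0/2<1$. Put $q=8\alpha f(\rho+1)$ and $k_0=4q$. In the next lemma and its proof, boundaries are taken in $H$.

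\begin{lemma}\label{lem:thinning}
Let $H$ be a connected graph with terminals $U$, such that every component of $H\setminus U$ has at most $f$ boundary vertices. Let $0<t\le t_0$, and suppose that for every fault set $F$, at most one component of $H\setminus F$ has more than $t$ terminals. Call this component $\Gamma(F)$, with $\Gamma(F)=\emptyset$ if there is none. One can compute in polynomial time a set $X$ such that:
\begin{enumerate}[(1)]
\item every component of $H\setminus X$ has at most $3t/2$ terminals and at most $k_0$ boundary vertices;
\item for every fault set $F$, at most $q$ vertices of $X$ lie outside $\Gamma(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the set $X$ given by Lemma \ref{lem:lp}. Call a component $D$ of $H\setminus X$ \emph{bad} if $|N(D)|>k_0$. We enlarge $X$ in rounds, keeping the following invariant after $i\le\rho$ rounds:
\begin{itemize}
\item for every fault set $F$, at most $8\alpha f(i+1)\le q$ vertices of $X$ lie outside $\Gamma(F)$;
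\item every bad component has at most $(3/4)^i\cdot3t/2$ terminals.
\end{itemize}
Under this invariant, a bad component $D$ contains a terminal. Otherwise it lies in a component $D_0$ of $H\setminus U$. For the fault set $F=N(D_0)$, the set $N(D)\subseteq D_0\cup F$ then avoids $\Gamma(F)$, so $|N(D)|\le q$. It follows that no bad component survives $\rho$ rounds.

In one round, we add to $X$ a set $C_D\subseteq D$ for every bad $D$. It suffices to ensure two properties:
\begin{enumerate}[(a)]
\item every component of $H[D\setminus C_D]$ is not bad, or has at most $\frac34|U\cap D|$ terminals;
\item for every fault set $F$, at most $8\alpha|F\cap D|$ vertices of $C_D$ lie outside $\Gamma(F)$.
\end{enumerate}

Apply Lemma \ref{lem:lp} to $H[D]$ with threshold $|U\cap D|/2$, obtaining a nonempty set $W$. An \emph{exit path} starts in $W$, ends in $N(D)$, and has all but its last vertex in $D$. For an integer $\mu\ge1$, let $\varphi(\mu)$ be the minimum of $\mu|C\cap D|+|C\setminus D|$ over the sets $C\subseteq D\cup N(D)$ that meet all exit paths. By the max-flow min-cut theorem, there is a family of $\varphi(\mu)$ exit paths with distinct last vertices that uses each vertex of $D$ at most $\mu$ times. Any such $C$ meets $D$ or contains $N(D)$, so $\varphi(k_0+1)>k_0$.

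For the analysis, fix $F$ and write $a=|F\cap D|$. Let $M$ be the component of $H[D\setminus F]$ with more than half of the terminals of $D$, or $\emptyset$ if there is none. At most $\alpha a$ vertices of $W$ lie outside $M$. Call a path of the family \emph{spoiled} if it starts outside $M$ or meets $F\cap D$. At most $2\alpha\mu a$ paths are spoiled. The others lie in $M$, except for their last vertices. These last vertices are distinct members of $X$, so the invariant gives
\begin{equation}\label{eq:spoiled}
\text{if more than $q$ paths are unspoiled, then }M\subseteq\Gamma(F).
\end{equation}

\smallskip\noindent\textbf{Case 1: $\varphi(1)>k_0$.}
Take $C_D=W$, which satisfies (a). For $\mu=1$, more than $k_0-2\alpha f\ge q$ paths are unspoiled. By \eqref{eq:spoiled}, at most $\alpha a$ vertices of $W$ lie outside $\Gamma(F)$, which gives (b).

\smallskip\noindent\textbf{Case 2: $\varphi(1)\le k_0$.}
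Let $\mu$ be the largest integer with $\varphi(\mu)\le k_0$. Then $\varphi(\mu)\ge\varphi(\mu+1)/2>2q$. Let $C$ attain $\varphi(\mu)$, and take $C_D=C\cap D$. A component of $H[D\setminus C_D]$ that meets $W$ has its boundary in $C$, and $|C|\le k_0$. A component that avoids $W$ has at most $\frac34|U\cap D|$ terminals. This gives (a).

If $2\alpha\mu a>q$, then $|C_D|\le k_0/\mu<8\alpha a$, and (b) holds. Otherwise more than $q$ paths are unspoiled, so $M\subseteq\Gamma(F)$. Since the flow and the cut are optimal, each path meets $C$ exactly once, and each vertex of $C_D$ lies on exactly $\mu$ paths. A vertex of $C_D$ outside $\Gamma(F)$ lies only on spoiled paths. Hence there are at most $2\alpha a$ such vertices, and (b) holds again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:splitter}]
Take $U$ from Lemma \ref{lem:coarse}. Call a set \emph{heavy} if it contains more than half of $S$. Every heavy connected set meets $U$. Start with $D_0=V$ and the threshold $t_0$.

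In iteration $i$, apply Lemma \ref{lem:thinning} to $G[D_i]$ with terminals $U\cap D_i$ and threshold $t_i$, obtaining $X_i$. If $G[D_i\setminus X_i]$ has a heavy component, call it $D_{i+1}$ and continue with $t_{i+1}=|U\cap D_{i+1}|/2$. The hypotheses of the lemma hold in each iteration. The bound of $f$ on boundaries passes to induced subgraphs. The uniqueness of $\Gamma(F)$ is Lemma \ref{lem:coarse}(2) for $i=0$, and for $i\geq 1$ it holds because $t_i$ is half the number of terminals.

For $i\geq1$ we have $1\le|U\cap D_i|\le(3/4)^{i-1}\cdot3t_0/2$, so the process stops at some $i\le\rho$. By induction, $|N(D_i)|\le ik_0$ in $G$. Output $U^+=X_i\cup N(D_i)$, and let $k=(\rho+1)k_0=O(f\log^3(2f))$.

A component of $G\setminus U^+$ inside $D_i$ is not heavy and has at most $k_0+ik_0\le k$ boundary vertices. A component outside $D_i$ is not heavy, since $D_i$ is, and its boundary lies in $N(D_i)$. This proves (S1). For every fault set $F$, all but $q$ vertices of $X_i$ lie in a single component of $G\setminus F$. Any other component has at most $q+ik_0\le k$ vertices of $U^+$, which proves (S2).
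\end{proof}

\section{A Lower Bound}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix a clique $B$ on $\lceil n/2\rceil$ vertices. Join each of the other $\lfloor n/2\rfloor\ge n/3$ vertices to exactly $f$ vertices of $B$, and add no other edges. There are at least $(n/(2f))^{fn/3}$ such graphs.

Let $s\notin B$, let $F\subseteq B$ have size $f$, and let $t\in B\setminus F$. Then $s$ and $t$ are disconnected in $G\setminus F$ exactly when $F$ is the neighborhood of $s$. So the sequence of all $n$ labels determines the graph. There are fewer than $2^{(\ell+1)n}$ sequences of labels of length at most $\ell$, and hence $\ell+1\ge\frac f3\log\frac n{2f}$.
\end{proof}

\appendix
\section{Sparse Recovery of Nonnegative Vectors}\label{sec:sketch}

The proof of Lemma \ref{lem:sketch} has three ingredients: perfect hashing \cite{FKS84}, a disperser used as a group test as in \cite{Ind02}, and Reed--Solomon decoding, which was applied to connectivity labels in \cite{IEWM23}. We use the explicit dispersers with logarithmic seed length and logarithmic entropy loss, in the following form.

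\begin{theorem}[Ta-Shma, Umans and Zuckerman \cite{TUZ07}]\label{thm:tuz}
There is a constant $c$ such that for every $\ell\ge2$ and every power of two $K\le2^\ell$, there is a bipartite graph with $2^\ell$ left vertices, left degree at most $\ell^c$, and $w_0\ge K/\ell^c$ right vertices, in which every $K$ left vertices have at least $w_0/2$ neighbors. The neighbors of a left vertex are computable in $\poly(\ell)$ time.
\end{theorem}

Note that necessarily $w_0\le2K\ell^c$.

\begin{proof}[Proof of Lemma \ref{lem:sketch}]
Let $\ell=\lceil2\log m\rceil$ and $M=2^\ell\ge m^2$. Take a prime $p$ with $\max\{\nu,M\}<p\le2\max\{\nu,M\}$. For $1\le a<p$, consider the map $\iota(y)=1+((ay\bmod p)\bmod M)$. Two distinct elements of $Y$ collide for at most $2(p-1)/M$ values of $a$. Since $\binom m2\cdot2/M<1$, some $a$ makes $\iota$ injective on $Y$, and we find it by exhaustive search. The key is $(p,a)$.

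Let $K$ be the least power of two greater than $2\tau\ell^{2c}$. The sketch of $z$ has two parts, both computed modulo $p$.
\begin{itemize}
\item If $K\le M$, take the graph of Theorem \ref{thm:tuz} with left vertices $1,\dots,M$. For each right vertex, store a \emph{counter}: the sum of $z_y$ over all $y$ for which $\iota(y)$ is adjacent to it.
\item For $0\le i<2K$, store $\sum_yz_y\,\iota(y)^i$ and $\sum_yz_y\,y\,\iota(y)^i$.
\end{itemize}
This is a linear map with $\tau\log^{O(1)}m$ entries, and (1) is immediate.

For (2), let $z\in\{0,\dots,m\}^Y$. As integers, the counters lie between $0$ and $m^2<p$. So the nonzero counters are exactly the neighbors of $\iota(\supp z)$. If there are more than $\tau\ell^c$ of them, then $|\supp z|>\tau$, and we report this. Otherwise $|\supp z|<K$, because $w_0/2\ge K/(2\ell^c)>\tau\ell^c$. The same bound holds trivially when $K>M$.

Each sequence of power sums is now the Reed--Solomon syndrome of a vector with fewer than $K$ nonzero entries, indexed by the distinct nonzero points $1,\dots,M$ of $\mathbb F_p$. The Berlekamp--Massey algorithm recovers both vectors, with roots found by trying all $M$ points. At position $\iota(y)$ they have the entries $z_y$ and $z_yy$. For $y\in\supp z$, the first entry is nonzero modulo $p$, so their ratio gives $y$. We thus obtain $\supp z$ and compare its size with $\tau$.
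\end{proof}

\end{document}
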